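# Non-Uniqueness for the Surface Diffusion Flow after a Singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that smooth initial data do not determine the surface diffusion flow in $\mathbb R^3$ beyond its first singularity. We construct a smooth embedded sphere whose neck closes at one point in finite time. Afterwards the surface can split into two parts, or the neck can reopen in a continuum of different ways. All these continuations are smooth and embedded and satisfy the energy equality. Each reopening is a limit of smooth embedded solutions whose initial data converge in $C^\infty$ to the same surface. Hence the classical flow has no continuous extension past singularities. The same holds for a drop meeting a plane at a right contact angle. The proof combines an instability estimate for small catenoidal necks, a sharp relative energy estimate, and a shooting argument.

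**AMS-Classification:** 53E40, 35K55, 35A02, 35B44

## 1 Introduction and Main Result

Surface diffusion governs the shape of a solid whose atoms migrate along its boundary. The model goes back to Mullins [17]. It conserves volume and is the $H^{-1}$-gradient flow of the area. Since the work of Nichols and Mullins [18], one of its main uses has been to describe how rods and particles break up. This requires following the flow through singularities, and it raises the question whether the initial shape determines what happens afterwards. We show that it does not.

More precisely, we consider surfaces $\Sigma_t\subset\mathbb R^3$ with
$$V=\Delta H\qquad\text{on }\Sigma_t. \tag{1.1}$$
Here $V$ is the outer normal velocity, $\Delta$ is the Laplace–Beltrami operator, and $H$ is the sum of the principal curvatures, which is positive on spheres. For a drop resting on the plane $\{z=0\}$ one adds the conditions
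$$\partial\Sigma_t\subset\{z=0\},\qquad \measuredangle(\Sigma_t,\{z=0\})=\alpha,\qquad \partial_nH=0\ \text{ on }\partial\Sigma_t, \tag{1.2}$$
where $n$ is the conormal.

Escher, Mayer, and Simonett [11] proved local well-posedness for closed surfaces. For curves with a contact angle, Abels and Butz treated rough initial data in [1] and used this to obtain a blow-up criterion in [2]. Before singularities, Kroemer and Laux [14] proved weak-strong uniqueness in the plane and for stationary solutions, and Cicalese, Fusco, Julin, and Kubin [9] proved consistency of a minimizing movement scheme in $\mathbb R^3$. Self-similar pinch-off was studied formally and numerically by Bernoff, Bertozzi, and Witelski [6], and it was recently constructed by Wheeler [20]. We know of no earlier result on uniqueness after a singularity has formed from smooth data.

For mean curvature flow the corresponding question is the fattening problem. Angenent, Chopp, and Ilmanen [4] gave numerical evidence of non-uniqueness in $\mathbb R^3$. Proofs are due to Ilmanen and White [13] and to Lee and Zhao [15], see also [7]. For embedded spheres, however, mean curvature flow through singularities is unique, by Choi, Haslhofer, and Hershkovits [8] and Bamler and Kleiner [5]. For surface diffusion, uniqueness fails already for embedded spheres of revolution.

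Our strategy is as follows. We take a nearly round solution which approaches a plane, grazes it, and recedes, and we join it to its mirror image by a small catenoidal neck. A neck of radius $a$ has one unstable mode, with growth rate of order $a^{-4}$. One shooting parameter suppresses this mode, and a second one makes the neck just close. An iteration over time scales shows that it closes at exactly one instant. The unstable mode then amplifies arbitrarily small changes of the data to a definite size.

Our main result is the following.

**Theorem 1.1 (Non-Uniqueness after the First Singular Time).** *There are times $0<T_*<T_1$ and a smooth embedded sphere $\Sigma_0\subset\mathbb R^3$, invariant under rotations about the $z$-axis and under $z\mapsto-z$, with the following properties.*

1. *The solution $\Sigma_t$ of (1.1) is smooth and embedded for $t<T_*$. As $t\uparrow T_*$, it converges to the union $\Sigma_*$ of two strictly convex closed $C^6$-surfaces which touch only at the origin. The waist radius is $a(t)=(T_*-t)^{2+o(1)}$, and $\Sigma_t/a(t)$ converges locally to a catenoid.*

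2. *The solutions of (1.1) starting from these two surfaces are smooth, embedded, and disjoint for all $t>T_*$. They converge to two round spheres as $t\to\infty$.*

3. *For every $\omega\in[0,1]$ there is a solution $\Sigma^\omega_t$, $T_*<t\le T_1$, consisting of smooth connected embedded spheres, which converges to $\Sigma_*$ as $t\downarrow T_*$. The surfaces $\Sigma^\omega_{T_1}$ are pairwise distinct.*

4. *For every $\omega\in[0,1]$ there is a sequence of solutions, smooth and embedded on all of $[0,T_1]$, whose initial surfaces converge to $\Sigma_0$ in $C^\infty$ and which converge smoothly to $\Sigma^\omega_t$ for $T_*<t\le T_1$.*

*Convergence to $\Sigma_*$ holds in the Hausdorff distance, and in $C^1$ away from the origin. For each continuation, the enclosed sets $\Omega_t$ satisfy*
$$\frac{d}{dt}\int_{\Omega_t}\zeta=-\int_{\partial\Omega_t}\nabla H\cdot\nabla\zeta\quad(\zeta\in C^\infty(\mathbb R^3)),\qquad \frac d{dt}|\partial\Omega_t|=-\int_{\partial\Omega_t}|\nabla H|^2 \tag{1.3}$$
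*in integrated form across $T_*$.*

By item 4, the result does not depend on a choice of weak formulation. Every notion of solution which contains the classical solutions and their limits is non-unique for $\Sigma_0$. In our example $\int|A|^2$ stays bounded, where $A$ is the second fundamental form. So the divergence of the trace-free curvature integral conjectured in [20] does not occur here.

The relative energy we use comes from Fischer, Hensel, Laux, and Simon [12] and was applied to surface diffusion in [14]. The shooting follows Ważewski's principle, and the idea of looking for non-uniqueness at a threshold is familiar from [13].

Section 2 collects facts on nearly round solutions and on the catenoid. Section 3 describes surfaces with a small neck, and Section 4 treats the linearized flow. The relative energy estimates are proven in Section 5 and the main result in Section 6.

## 2 Preliminaries and Basic Tools

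The construction uses small parameters $\varepsilon$ (size of a neighborhood), $\delta$ (deviation from a sphere), and $\tau$ (length of time), chosen in this order. The constants $c,C>0$ do not depend on them unless stated otherwise.

### 2.1 Classical Solutions and Flows Near a Sphere

We use two known results on closed immersed surfaces in $\mathbb R^3$.

**(A)** A smooth initial surface has a unique maximal smooth solution of (1.1). On compact time intervals it depends smoothly on the data, see [11]. In particular, symmetries are preserved.

**(B)** There are $\varepsilon_*,c>0$ with the following property. Suppose that at time $t_0$ the integral of $|A|^2$ over the preimage of every ball of radius $\rho$ is at most $\varepsilon_*$. Then the solution exists on $[t_0,t_0+c\rho^4]$, and for $t>t_0$ in this interval $|\nabla^kA|$ is bounded in terms of $k$, $\rho$, and $t-t_0$. See Theorems 20 and 21 in [19].

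Let $\mathbb S$ be the unit sphere with center $e_z=(0,0,1)$, and let $\vartheta$ be the polar angle measured from its south pole. The *radial graph* of $u=u(\vartheta)$ is the surface at distance $e^{u}$ from $e_z$. Its *pole height* is $g=1-e^{u(0)}$. We write $|\cdot|_k$ for the norm of $C^k(\mathbb S)$.

**Lemma 2.1.** *Fix a bounded time interval starting at $0$. For $|u_0|_{13/2}$ small, (1.1) has a solution $u$ in the parabolic Hölder space $C^{13/2,13/8}$, which depends smoothly and Lipschitz continuously on $u_0$. If two data differ by $v$, the difference $\gamma(t)$ of the pole heights satisfies*
$$|\gamma(0)|\le C|v(0)|,\qquad|\gamma'(0)|\le C|v|_4,\qquad t^k|\gamma^{(k)}(t)|\le Ct^{13/8}|v|_{13/2}\quad(k=2,3).$$

*Proof.* We use the parameter trick of Angenent [3]. Write the flow as $u_t=\mathcal N(u)$, where $\mathcal N(0)=0$ and $\mathcal N'(0)=-\Delta(\Delta+2)$. By Schauder theory and the implicit function theorem, the solution of $u_t=\mu\mathcal N(u)$ depends smoothly on $(\mu,u_0)$ near $(1,0)$.

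The pole height of this solution is $g(\mu t)$. Thus $t^kg^{(k)}=\partial_\mu^kg(\mu t)|_{\mu=1}$ depends Lipschitz continuously on $u_0$ in $C^{13/8}$. For $k\ge2$ it vanishes at $t=0$ together with its derivative, because $g(0)$ and $\mu g'(0)$ are affine in $\mu$. This gives the third estimate. The first two follow from the definition of $g$ and the equation. ∎

A *comparison flow* is such a solution whose norm is below a small fixed constant. Its surfaces are uniformly convex, and their lowest point is the south pole.

**Lemma 2.2 (A Grazing Solution).** *There is $T_0\geq1$ such that for all small $\delta$ there is a smooth comparison flow $S^0(t)$, $-\frac12\le t\le T_0$, of norm at most $C\delta$, whose pole height satisfies*
$$g^0(t)=c_0t^2+O(|t|^3)\ \text{ with }c_0=c_0(\delta)>0,\qquad g^0>0\ \text{ on }(0,T_0].$$
*Every rotationally symmetric solution starting sufficiently close to $S^0(T_0)$ in $C^{13/2}$ is global, stays convex and inside $\{z\ge\delta/2\}$, and converges to a round sphere.*

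*Proof.* The Legendre polynomial $P_k(\cos\vartheta)$ is an eigenfunction of $\mathcal N'(0)$ with eigenvalue $-k(k+1)(k(k+1)-2)$. The kernel is tangent to the manifold of spheres. Let $\mathfrak d$ be the $C^{13/2}$-distance to this manifold. By Lemma 2.1, near $u=0$ the flow over a suitable fixed time halves $\mathfrak d$ and moves $u$ by at most $C\mathfrak d$. By iteration the solution is global, converges to a sphere, and moves by at most $C_0\mathfrak d(u_0)$ in total.

Now start at time $-1$ from the value of the linearized solution $\delta(e^{-24t}P_2-\frac15e^{-120t}P_3)$. The pole height is
$$\delta\left(\tfrac15e^{-120t}-e^{-24t}\right)+O_{T_0}(\delta^2)\qquad\text{in }C^3([-\tfrac34,T_0+1]).$$
It has a nondegenerate minimum near $t=0$ and increases afterwards. Shift $t$ and $z$ so that this minimum is attained at $t=0$ and equals $0$. Then $g^0(T_0)\geq\frac34\delta$, while $\mathfrak d\le C\delta e^{-24T_0}+O_{T_0}(\delta^2)$ at time $T_0$. It suffices to choose $T_0$ large and then $\delta$ small. ∎

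### 2.2 An Estimate on the Catenoid

On the half catenoid $(r,z)=(\cosh x,x)$, $x\ge0$, put
$$\|\varphi\|_X^2=\int_0^\infty\Big(\varphi_x^2+\frac{\varphi^2}{\cosh^2x}\Big)dx,\qquad Q_0(\varphi)=\int_0^\infty\Big(\varphi_x^2-\frac{2\varphi^2}{\cosh^2x}\Big)dx.$$
Let $X$ be the Hilbert space of functions with finite norm. Its elements satisfy $|\varphi(x)|\le C(1+x)^{1/2}\|\varphi\|_X$. We write $Q_0(\cdot,\cdot)$ for the bilinear form, $\|\cdot\|_2$ for the norm of $L^2((0,\infty),dx)$, and $\mathcal L=\cosh^{-2}x\,(\partial_x^2+2\cosh^{-2}x)$ for the Jacobi operator.

**Lemma 2.3.** *There is an even $\psi\in C_c^\infty(\mathbb R)$ such that $\mathsf e=\psi''/\cosh^2x$ satisfies*
$$Q_0(\varphi)+K\,Q_0(\varphi,\mathsf e)\int_0^\infty\varphi\psi\cosh^2x\,dx\ \ge\ c\|\varphi\|_X^2\qquad(\varphi\in X,\ 2\le K\le4), \tag{2.1}$$
$$Q_0(\mathsf e)<0,\qquad\|(\mathcal L\mathsf e)'\|_2<2|Q_0(\mathsf e)|,\qquad\tfrac12<\|\psi'\|_2^2<2. \tag{2.2}$$

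*Proof.* In the variable $\tanh x$, the form $Q_0$ is diagonalized by the even Legendre polynomials, with eigenvalues $-2,4,18,\dots$. So it is nondegenerate of index one. It is therefore coercive on the $Q_0$-orthogonal complement of any vector on which it is negative.

Minimize $Q_0(\mathsf e)$ over $\mathsf e\in X$ under the constraint $\|w\|_2\le1$, where $w(x)=\int_0^x\mathsf e\cosh^2$. The infimum is negative. Indeed, cut off the constant $1$ slowly, make $w$ compactly supported by subtracting a small bump very far out, and normalize. Since $X$ embeds compactly into $L^2(\cosh^{-2}x\,dx)$, Ehrling's lemma gives $Q_0(\mathsf e)\ge\frac12\|\mathsf e\|_X^2-C\|w\|_2^2$. So a minimizer exists, with $\|w\|_2=1$ and $Q_0(\mathsf e)=-\mu<0$.

After even extension of $\mathsf e$, the Euler–Lagrange equation is $(\mathcal L\mathsf e)'=-\mu w$. Thus $\psi=-\mathcal L\mathsf e/\mu$ is smooth and even, and $\psi'=w$. In the arc length $s=\sinh x$, the equations $\psi''=\mathsf e\cosh^2x$ and $\mathcal L\mathsf e=-\mu\psi$ form a linear system whose coefficients converge to those of $\psi_{ssss}+\mu\psi=0$. The limit has no imaginary characteristic roots, so every solution grows or decays exponentially in $s$, cf. [10]. Since $\psi,\mathsf e=O(\sqrt x)$, they decay exponentially with all derivatives.

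We have $\int\varphi\psi\cosh^2x\,dx=Q_0(\varphi,\mathsf e)/\mu$. Write $\varphi=k\mathsf e+\varphi^\perp$ with $Q_0(\varphi^\perp,\mathsf e)=0$. Then the left side of (2.1) equals $(K-1)\mu k^2+Q_0(\varphi^\perp)$, which is coercive. Moreover, $\|(\mathcal L\mathsf e)'\|_2=\mu$. Hence (2.1) and (2.2) hold, and they persist when $\psi$ is cut off sufficiently far out. ∎

## 3 Reduction to the Profile Curve

Consider a smooth immersed sphere of revolution which is symmetric under $z\mapsto-z$. One half $M$ of it has a profile $(r,z)(s)$, parametrized by arc length, with tangent $(\cos\theta,\sin\theta)$ and outer normal $\nu=(\sin\theta,-\cos\theta)$. The profile starts at the waist $(a,0)$ with $\theta=\pi/2$ and ends on the axis at the north pole. The principal curvatures are $\kappa_1=\theta_s$ and $\kappa_2=\sin\theta/r$. We write
$$\int_M\varphi=\int\varphi\,r\,ds,\qquad\|\varphi\|^2=\int_M\varphi^2,\qquad D=\|H_s\|^2,\qquad Q(\varphi)=\|\varphi_s\|^2-\||A|\varphi\|^2 .$$
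We also use the weight $\lambda=\log(4/r)$ and the conformal coordinate $x=\int_0^sds/r\in[0,\infty)$. Through $x$, functions on $M$ are identified with functions on the half catenoid. Note that $\|\varphi_s\|=\|\varphi_x\|_2$.

**Definition 3.1.** $M$ is *admissible* if $D<\varepsilon^2$ and there is $s_1$ such that:

- the *outer part* $\{s\ge s_1\}$ is a radial graph over $\{\vartheta\ge\pi/6\}$ with $C^1$-norm less than $\varepsilon$;
- $r_s\ge0$ on the *inner part* $\{s\le s_1\}$.

**Lemma 3.2.** *Let $\varepsilon$ be small and $M$ admissible. Then $a\le C\varepsilon$, $D>0$, and $|H|\le C\lambda^{1/2}$. The Hausdorff distance from $M$ to $\mathbb S$ tends to zero with $\varepsilon$. On the outer part, $|A|\le C\lambda^{1/2}$. On the inner part, $r_s>0$ for $s>0$, $r$ is comparable to $a+s$, $-\pi/3\le\theta\le\pi/2$, and*
$$r\sin\theta=a+O(r^2\lambda^{1/2}),\qquad|A|\le C(ar^{-2}+\lambda^{1/2}),\qquad x=\log(r/a)+O(1). \tag{3.1}$$
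*For fixed $R$ and small $\varepsilon$,*
$$(r,z)/a=(\cosh x,x)+O_R(a|\log a|^{1/2})\qquad\text{in }C^2([0,R]). \tag{3.2}$$
*In particular, admissibility is an open condition.*

*Proof.* The quantity $F=r\sin\theta-\frac12Hr^2$ is the classical first integral of the Delaunay surfaces. We have
$$(r\sin\theta)_s=Hrr_s,\qquad F_s=-\tfrac12H_sr^2,\qquad\kappa_2-\kappa_1=2F/r^2,\qquad|H(x)-H(x')|\le\varepsilon|x-x'|^{1/2}.$$
Since $F$ vanishes at the north pole, $|F|\le C\varepsilon r^2$ on the outer part. At $s_1$ we have $r=\frac12+O(\varepsilon)$ and $\theta=\frac\pi6+O(\varepsilon)$, hence $H=2+O(\varepsilon)$. The bounds on the outer part follow.

Let $s_2$ be the last point before $s_1$ with $|\sin\theta|=\frac34$. On $[s_2,s_1]$ we have $ds\le2\,dr$. So $|H-2|\le C\varepsilon\lambda^{1/2}$, $|F|\le C\varepsilon$, and $\sin\theta=r+O(\varepsilon/r)$ there. This forces $r(s_2)\le C\varepsilon$ and shows that this piece is close to $\mathbb S$.

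Dilate by $1/r(s_2)$. Then $H(s_2)$ and $D$ tend to zero with $\varepsilon$. Apply Gronwall's lemma to the system $r_s=\cos\theta$, $\theta_s=H-\sin\theta/r$. It shows that, going backwards from $s_2$, the dilated profile is $C^2$-close to a catenary on bounded intervals. Within bounded distance this catenary reaches its waist, where $r$ has a nondegenerate minimum. Since $r_s\ge0$ and $r_s(0)=0$, the point $s=0$ is the unique zero of $r_s$ near this waist.

So $a$, $s_2$, and $r(s_2)$ are comparable, $r_{ss}(0)>0$, and $|H|\le C\lambda^{1/2}$ everywhere. Gronwall's lemma from $s=0$ gives (3.2). Integration of $(r\sin\theta)_s$ gives the first two formulas in (3.1), and the third follows from $dx=dr/(r\cos\theta)$. Finally, $D=0$ would imply $F\equiv0$ and so $aH(0)=2$, which is impossible. ∎

We record three consequences. First,
$$|\varphi|\le C\lambda^{1/2}(\|\varphi_s\|+\|\varphi\|). \tag{3.3}$$
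Second, for any $\eta'>0$ and $\varepsilon\le\varepsilon(\eta')$,
$$\||A|\varphi\|\le C(\|\varphi\|_X+\|\varphi\|),\qquad|Q(\varphi)-Q_0(\varphi)|\le\eta'\|\varphi\|_X^2+C_{\eta'}\|\varphi\|^2. \tag{3.4}$$
To see this, use (3.2) for $x\le R$. For $x\ge R$, the terms $a^2r^{-4}$ and $\cosh^{-2}x$ contribute at most $C\|\varphi\|_X^2\int_R^\infty(1+x)e^{-2x}dx$. In $\int_M\lambda\varphi^2$, use (3.3) where $r$ is small.

Third, let $w_s=r\varphi$. If $w$ vanishes at the waist, then the inequalities of Cauchy–Schwarz and Hardy give
$$\sup|w/r|+\|w/r^2\|\le C\|\varphi\| \tag{3.5}$$
on the inner part. If $w$ vanishes at the north pole, the same holds on the outer part.

## 4 The Linear Problem

We call $M(t)$ a solution if the doubled surface solves (1.1). Let $M(t)$ be an admissible solution. Let $\varphi$ be either $V$, or the normal velocity in $\sigma$ of a smooth family of solutions $M_\sigma(t)$ which all enclose the same volume. Put
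$$w=\int_0^s\varphi\,r\,ds,\qquad N=\|w\|_2^2,\qquad y_\varphi=\int_M\varphi\,\psi(x)=-\int_0^\infty w\psi'\,dx .$$
The function $w$ vanishes at both ends, and $N$ is the squared $H^{-1}$-norm of $\varphi$. The number $y_\varphi$ measures the unstable component of $\varphi$. For $\varphi=V$ we have $w=H_x$ and $N=D$, and we write $y=y_V$. Note that
$$\|\varphi\|^2\le\|\varphi\|_XN^{1/2},\qquad y_\varphi^2\le2N,\qquad|y_\varphi|\le Ca^2\|\varphi\|_X. \tag{4.1}$$

**Lemma 4.1.** *For $\varepsilon$ small and $2\le K\le4$,*
$$\frac d{dt}(N-Ky_\varphi^2)\le-c\|\varphi\|_X^2+C(1+\|V\|_X^2)N. \tag{4.2}$$

*Proof.* Derivatives in $t$ and $\sigma$ are taken in the normal direction. We first show that $\partial_tw=\partial_\sigma(rH_s)$; for $\varphi=V$ this is trivial with $\sigma=t$. Let $\mathcal V=\int_0^s\frac12r^2z_s\,ds$. The one-form $d\mathcal V-\frac12r^2dz$ vanishes in the tangential direction, and its values on $\partial_\sigma$ and $\partial_t$ are $w$ and $rH_s$. Its differential $-r\,dr\wedge dz$ vanishes on a pair of normal vectors, and $[\partial_t,\partial_\sigma]$ is tangential. The identity follows.

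A normal variation $\varphi$ changes $H$, $r$, and $ds$ at the rates $-\Delta\varphi-|A|^2\varphi$, $\kappa_2\varphi r$, and $\kappa_1\varphi\,ds$. Therefore
$$\partial_tw=-(\Delta\varphi+|A|^2\varphi)_x+(\kappa_2-\kappa_1)\varphi H_x,\qquad\partial_t\,dx=(\kappa_1-\kappa_2)V\,dx. \tag{4.3}$$
With $q=w/r$ we obtain
$$N'=-2Q(\varphi)+\int_M(\kappa_2-\kappa_1)(2\varphi H_sq-Vq^2).$$
By (3.5), the integral is at most $C\||A|\varphi\|\|\varphi\|+C\||A|V\|\|\varphi\|N^{1/2}$. From (3.4), (4.1), and Young's inequality we get, for any $\eta'>0$ and small $\varepsilon$,
$$N'\le-2Q_0(\varphi)+\eta'\|\varphi\|_X^2+C_{\eta'}(1+\|V\|_X^2)N .$$

On the support of $\psi$ we have $|A|\le C/a$ and $|\varphi|\le C\|\varphi\|_X$, and likewise for $V$. So (4.3) gives
$$y_\varphi'=Q(\varphi,r^{-2}\psi'')+a^{-1}O\big(\|\varphi\|_X+\|V\|_XN^{1/2}\big).$$
By (3.2), up to errors $o(1)\|\varphi\|_X$ as $\varepsilon\to0$,
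$$a^2Q(\varphi,r^{-2}\psi'')=Q_0(\varphi,\mathsf e),\qquad a^{-2}y_\varphi=\int_0^\infty\varphi\psi\cosh^2x\,dx .$$
Thus $(y_\varphi^2)'$ is twice the product of these two right-hand sides, up to an error $o(1)(\|\varphi\|_X^2+\|V\|_X^2N)$. Now (2.1) yields the claim. ∎

We call an admissible solution *slow* if $D\ge4y^2$ at all times.

**Corollary 4.2.** *Consider admissible solutions on an interval of length at most $2\tau$, with $D\le C\delta^2$ initially.*

1. *If $D\le4y^2$ at some time, then $D<4y^2$ at all later times.*
2. *A slow solution satisfies $\sup D+\int\|V\|_X^2\,dt\le C\delta^2$.*
3. *Let the solution be slow, and let $y_\varphi>0$ and $N<2y_\varphi^2$ initially. Then $y_\varphi\ge\frac12N^{1/2}$ throughout, and for $t\le t'$*
$$N(t)\le CN(t')\exp\Big(-c\int_t^{t'}a^{-4}\Big). \tag{4.4}$$

*Proof.* Since $D<\varepsilon^2$, (4.2) gives $(D-Ky^2)'\le-c\|V\|_X^2+CD$. If $D=4y^2$, the right side is at most $(C-ca^{-4})D<0$ by (4.1). This proves item 1. For a slow solution $D-2y^2\ge D/2$, so Gronwall's lemma with $K=2$ proves item 2.

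For item 3, let $k=C(1+\|V\|_X^2)$ be the coefficient in (4.2). By item 2, $\exp\int k\le\frac43$. The functions $Z_i=i\,e^{\int k}y_\varphi^2-N$, $i=2,3$, satisfy $Z_i'\ge c\|\varphi\|_X^2+kZ_i$. So $Z_2$ stays positive. This gives $N\le4y_\varphi^2$, $y_\varphi>0$, and $y_\varphi^2\le Z_3\le4y_\varphi^2$. By (4.1), $Z_3$ is comparable to $N$ and $Z_3'\ge ca^{-4}Z_3$. ∎

The next lemma provides the shooting parameter for the unstable mode.

**Lemma 4.3.** *Let $M$ be admissible with $D\le C\delta^2$, and let $\varkappa=C_1\delta$ with $C_1$ large. For $|\sigma|\le1$, define $M_\sigma$ by replacing the function $r(z)^2$ near the waist with*
$$r(z)^2-2\sigma\varkappa a^3\psi''(z/a).$$
*Then $M_\sigma$ is admissible, encloses the same volume as $M$, and has $D\le C\varkappa^2$. For $\sigma=\pm1$ it satisfies $D<4y^2$ and $\pm y>0$. Its normal velocity $\varphi$ in $\sigma$ satisfies $y_\varphi>0$ and $c\varkappa^2a^8\le N<2y_\varphi^2$.*

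*Proof.* The volume is unchanged because $\int_0^\infty\psi''=0$. Write $r=a\varrho(z/a)$. Then $aH$ is a smooth function of $(\varrho,\varrho',\varrho'')$ which can be solved for $\varrho''$. By (3.2) and the bound on $D$, $\varrho-\cosh$ is $o(1)$ in $W^{3,2}$ on bounded intervals as $\varepsilon\to0$.

The function $\varrho$ is changed by $-\sigma\varkappa a(\mathsf e\cosh+o(1))$ in $W^{3,2}$. On the catenoid this is the normal displacement $-\sigma\varkappa a\mathsf e$. Hence $H$ is changed by $\sigma\varkappa(\mathcal L\mathsf e+o(1))$ in $W^{1,2}$. It follows that
$$D^{1/2}\le\varkappa\big(\|(\mathcal L\mathsf e)'\|_2+o(1)\big)+C\delta,\qquad y=\sigma\varkappa\big(|Q_0(\mathsf e)|+o(1)\big)+O(\delta).$$
Furthermore, $w=-\varkappa a^4\psi'(z/a)$. All claims now follow from (2.2). ∎

From now on $\varepsilon$ is fixed.

## 5 The Relative Energy Estimate

We compare an admissible $M$ with a surface $S$ of a comparison flow, with pole height $g$. Let $d$ be the signed distance to $S$, positive outside. Put
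$$\xi=\nabla d,\qquad h=\operatorname{div}\xi,\qquad f=H-h,\qquad\beta=|\nu-\xi|,\qquad E=\tfrac12\|\beta\|^2 .$$
In this section $\nabla$ is the Euclidean gradient, and $\Delta$ is the Laplacian of $M$. By Lemma 3.2, $\xi\cdot\nu\ge-\frac12$. Since $d_s^2=\beta^2-\beta^4/4$, it follows that $|d_s|\le\beta\le|d_s|+2d_s^2$. Since $\nabla^2d\,\xi=0$,
$$\Delta d=h-\nabla^2d(\nu,\nu)-H\xi\cdot\nu=-f+O(\lambda^{1/2}\beta^2). \tag{5.1}$$
At the waist, $d(0)=g+O(a^2)$ and $d_s(0)=-1+O(a^2)$.

Let $\ell$ be a small length, and let $\ell^9\le G\le\ell^7$. The number $G$ will be the size of $g$ during a time $\ell^4$. Put
$$\Lambda=\log(1/\ell),\qquad L=\log(\ell/G)\in[6\Lambda,8\Lambda],\qquad\Gamma=G\Lambda^{-1/2}.$$
We expect $d\approx a\log(\ell/r)$ for $r\le\ell$, and thus $g\approx aL$ and $2LE\approx g^2$. To measure the deviation from this, fix a smooth cutoff $0\le\chi\le1$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Define
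$$P=\ell^{-2}\int_0^\ell\chi(r/\ell)(z_S-z_M)\,r\,dr,\qquad\Pi=\frac{|P|}\Gamma+\Lambda^{1/25}\frac{(2LE-g^2)_+}{G^2}.$$
Here $z_S(r)$ and $z_M(r)$ are the heights of the two surfaces near the origin, with $z_M=0$ for $r<a$. Below, $\eta$ is a small absolute constant, fixed in Lemma 6.3, and $\ell$ is sufficiently small.

**Lemma 5.1.** *Let $|g|\le10G$ and $E\le10\Gamma^2$. Then*
$$a\le CG/\Lambda,\quad a^2|\log a|\le C\Gamma^2,\quad|d|\le CG,\quad\int_M\lambda\beta^2\le C\Lambda G^2,\quad\|f\|^2\le C\Gamma(\|f_s\|+\Gamma). \tag{5.2}$$
*If also $|P|\le C\Gamma$, then*
$$|aL-g|\le C\Gamma+C\ell^2\|f_s\|, \tag{5.3}$$
$$c(aL-g)^2\le2LE-g^2+CG\Gamma. \tag{5.4}$$
*If in addition $aL\ge\eta G/4$, then the doubled surface is embedded.*

*Proof.* By (3.1), $\beta\ge a/(2r)$ for $2a\le r\le a^{2/3}$. So $E\ge ca^2|\log a|$, which gives the bounds on $a$. The next two bounds follow by splitting $\int|d_s|\,ds$ and $\int_M\lambda\beta^2$ at $r=G$, using $\beta\le2$ for $r\le G$ and the energy for $r\ge G$. Testing (5.1) with $f$ and using (3.3), we obtain
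$$\|f\|^2\le\|f_s\|\|d_s\|+a|f(0)|+C\int_M\lambda^{1/2}\beta^2|f|\le C\Gamma(\|f_s\|+\|f\|).$$
This completes (5.2). We also note that $\|\Delta d\|\le\|f\|+C\Lambda^{1/2}G$.

Let $d[\rho]$ and $x[\rho]$ denote the values at the point of the inner part with $r=\rho$. For $r\le\ell$ we have $z_S-z_M=d\,(1+O(r^2))$ and $|d-d[\ell]|\le C\Gamma(1+\log(\ell/r))^{1/2}$. So $|P|\le C\Gamma$ implies $|d[\ell]|\le C\Gamma$. Next,
$$rd_s=ad_s(0)+\int_0^s\Delta d\;r\,ds. \tag{5.5}$$
By (3.5), this gives $|g-d[\ell]-ax[\ell]|\le C\ell\|\Delta d\|+C\Gamma$. Since $a\log(G/a)\le C\Gamma$, we have $ax[\ell]=aL+O(\Gamma)$. Now (5.3) follows from (5.2).

For (5.4), put $r_*=G^{1/2}/\Lambda$, $L'=\log(r_*/G)$, and $L''=\log(\ell/r_*)$. Both logarithms are comparable to $\Lambda$, and $L'+L''=L$. Inserting $|\Delta d|\le C\lambda^{1/2}$ into (5.5), we find
$$d[G]=g+O(\Gamma),\qquad d[r_*]=g-aL'+O(\Gamma).$$
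The pieces $G\le r\le r_*$ and $r_*\le r\le\ell$ have lengths $L'+O(1)$ and $L''+O(1)$ in the variable $x$. By the Cauchy–Schwarz inequality on each piece,
$$2E\ge\int d_x^2\,dx\ge a^2L'+\frac{(g-aL')^2}{L''}-\frac{CG\Gamma}\Lambda=\frac{g^2}L+\frac{L'}{LL''}(aL-g)^2-\frac{CG\Gamma}\Lambda .$$

Finally, let $aL\ge\eta G/4$. By Lemma 3.2, $M$ itself is embedded, so it suffices to show $z>0$ for $s>0$.

- On the inner part with $r\le r_*$, (3.1) gives $\sin\theta>0$, because $r_*^2\Lambda^{1/2}\ll a$.
- On the inner part with $r_*\le r\le\Lambda G^{1/2}$, we have $d\le d[r_*]+C\Gamma(\log\Lambda)^{1/2}<g$. Since $S\subset\{z\ge g\}$, it follows that $z\ge g-d>0$.
- Elsewhere, the nearest point of $S$ has height at least $g+c\Lambda^2G$, and $|d|\le CG$. ∎

Estimate (5.3) is useful only at most times. Combined with (5.4) and the energy balance, it determines the waist radius at every time.

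**Proposition 5.2.** *Let $M(t)$ be a slow solution as in Corollary 4.2, and let $S(t)$ be a comparison flow. Let $I$ be an interval of length at most $2\ell^4$ on which $|g|+\ell^4|g'|\le10G$. Suppose $\Pi\le2$ at the left endpoint of $I$. Then on $I$*
$$E\le10\Gamma^2,\qquad|P|\le C\Gamma,\qquad\int_I\|f_s\|^2dt\le20\Gamma^2,\qquad|aL-g|\le C\Lambda^{-1/50}G .$$

*Proof.* Initially $E<9\Gamma^2$. We work on the maximal initial subinterval on which $E+\frac12\int\|f_s\|^2dt\le10\Gamma^2$, and improve this bound.

Let $W=-\partial_td$. This is the velocity of $S$, extended so that $\xi\cdot\nabla W=0$. Differentiating $E=\int_M(1-\xi\cdot\nu)$ gives
$$E'=\int_MfV+\int_M\nu\cdot\nabla W-ad_s(0)a'. \tag{5.6}$$
Since $V=\Delta H$ and $H_s(0)=0$,
$$\int_MfV=-\|f_s\|^2+\int_Mf\Delta h+af(0)h_s(0).$$
We have $\Delta h=\Delta_{\mathbb R^3}h-\nabla^2h(\nu,\nu)-H\nu\cdot\nabla h$. On $S$, the same expression with $\xi$ and $h$ in place of $\nu$ and $H$ equals $W$. Hence $|\Delta h-W|\le C(|d|+\beta+|f|)$.

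Next, test (5.1) with $W$. We use $d_sW_s=-(\xi\cdot\nu)\,\nu\cdot\nabla W$, and $W=-g'+O(a)$ at the waist. This gives
$$\int_MfW+\int_M\nu\cdot\nabla W=ag'+O\Big(a^2+\int_M\lambda^{1/2}\beta^2\Big).$$
By (5.2), (3.3), and $|a'|\le C\|V\|_X$, we conclude that
$$\big(E-\tfrac12a^2\big)'+\tfrac12\|f_s\|^2\le ag'+C\Lambda G^2+CG^3\|V\|_X. \tag{5.7}$$

The heights $z_M$ and $z_S$ each satisfy $rz_t=-(rH_s)_r$, and $H_s=0$ at the waist. At equal radius, the values of $H_s$ on $M$ and on $S$ differ by $f_s+O(\beta+|d|)$. So $|P'|\le C\ell^{-2}(\|f_s\|+G)$, and thus $|P|\le C\Gamma$.

Now (5.3) applies and shows that
$$\int|a-g/L|\,|g'|\,dt\le CG\Gamma/\Lambda .$$
We may therefore replace $ag'$ in (5.7) by $(g^2/2L)'$ and integrate. The result is
$$2LE-g^2+L\int\|f_s\|^2dt\le C\Lambda^{-1/25}G^2 .$$
Since $g^2/(2L)\le\frac{100}{12}\Gamma^2$, this gives $E+\frac12\int\|f_s\|^2dt\le9\Gamma^2$. So the bounds hold on all of $I$. The last claim follows from (5.4). ∎

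To pass to a smaller scale, we replace the comparison flow by a better one.

**Proposition 5.3.** *In Proposition 5.2, suppose that $S$ is defined up to time $T_0$ and has norm at most $C\delta$. Then every subinterval of $I$ of length $\ell^4/8$ contains a time $t'$ for which there is a comparison flow $\hat S$ on $[t',T_0]$ with the following properties.*

1. *At time $t'$, the pair $(M,\hat S)$ has $\Pi\le1$ for the scale $\hat\ell=2^{-1/4}\ell$ and any permitted $\hat G\in[G/8,G]$.*
2. *The distance between $\hat S$ and $S$ in $C^{13/2,13/8}$ is at most $C\ell^{1/2}$.*
3. *With $\gamma=\hat g-g$ and $\bar t=(t-t')/\ell^4$,*
$$|\gamma|+\ell^4|\gamma'|\le C\Lambda^{-1/5}G(1+\bar t)^{13/8},\qquad\ell^{4k}|\gamma^{(k)}|\le C\Lambda^{-1/5}G\,\bar t^{\,13/8-k}\quad(k=2,3). \tag{5.8}$$

*Proof.* Choose $t'$ with $\ell^2\|f_s\|\le13\Gamma$, and work at this time. Put $B=\Gamma/\ell$ and $m=\ell\Lambda^{-1/20}$, so that $mB=G\Lambda^{-11/20}$. By Lemma 5.1,
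$$\|f\|+\|\Delta d\|\le CB,\qquad aL=g+O(\Gamma),\qquad a\le CmB .$$
By (5.5) and (3.5), on the inner part
$$\beta\le a/r+Ca^2/r^2+CB. \tag{5.9}$$
In the same way, $\sup\beta+\|\beta/r\|\le CB$ on the complement of the inner piece $r\le m/4$.

So $M$ is a radial graph for $\vartheta\ge m/2$. Let $v=u_M-u_S$ be the difference of the graph functions. Then $|v|\le C|d|$. The normal of a radial graph makes the angle $\arctan u_\vartheta$ with the radial direction, and $|\partial_\vartheta u_S|\le Cr$. Hence $|v_\vartheta|\le C(\beta+r|d|)$. The mean curvature of a radial graph is given by
$$e^uH=\frac{2-u_\vartheta\cot\vartheta}{(1+u_\vartheta^2)^{1/2}}-\frac{u_{\vartheta\vartheta}}{(1+u_\vartheta^2)^{3/2}} .$$
Subtracting this formula for $M$ and $S$ yields $|v_{\vartheta\vartheta}|\le C(|f|+|v_\vartheta|/r+|v|)$. Thus $v$ is bounded by $CB$ in $C^1\cap W^{2,2}$ on $\{\vartheta\ge m/2\}$. Also $|v(m)|\le C|d[\ell]|+C\ell B\le C\Gamma$.

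The function $\tilde v=v(m)+(1-\chi(\vartheta/m))(v-v(m))$ is bounded by $CB$ in $C^1\cap W^{2,2}$ on all of $\mathbb S$. Let $v^*=e^{m^2\Delta_{\mathbb S}}\tilde v$. The standard estimates for the heat semigroup give
$$\|v^*-\tilde v\|_{W^{1,2}}+|v^*-\tilde v|_0\le CmB,\qquad|v^*|_k\le Cm^{1-k}B\quad(k=1,4,\tfrac{13}2).$$
In particular $|v^*(0)|\le C\Gamma$, and $|v^*|_k\le C\Lambda^{-1/5}G\ell^{-k}$ for $k=4,\frac{13}2$. Let $\hat S$ start from $u_S+v^*$. Items 2 and 3 follow from Lemma 2.1.

For item 1, first consider $\vartheta\ge m$. There $v=\tilde v$, so $\sup|\hat d|$ and the $L^2$-norm of $\hat\beta$ are at most $CmB$. On the inner part, $\hat\beta\le\beta+C|v^*|_1$, so $\hat\beta$ satisfies (5.9). Integrating inwards gives $|\hat d|\le CmB+Ca\log(2m/r)$ for $r\le2m$. Hence $|\hat P|\le CmB=C\Gamma\Lambda^{-1/20}$. Moreover,
$$(2\hat E)^{1/2}\le a\,x[\ell]^{1/2}+CmB,\qquad a^2x[\ell]=\big(g^2+O(G\Gamma)\big)/L .$$
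Since $\hat g=g+O(\Gamma)$ and $\hat L=L+O(1)$, we get $2\hat L\hat E-\hat g^2\le C\Lambda^{-1/20}G^2$. So $\Pi\le1$ for small $\ell$. ∎

## 6 The Shooting Argument

We fix $\delta$ and work on the time interval $[-\tau,\tau]$. Unless stated otherwise, $o(1)$ now refers to $\tau\to0$. Put
$$\tau_j=2^{-j}\tau,\qquad\ell_j=\tau_j^{1/4},\qquad G_0=c_0\tau^2 .$$
The quantities of Section 5 for the scales $(\ell_j,G_j)$ carry the index $j$. For $|b|\le1$, let $S^b=S^0+\frac b{100}G_0e_z$. On $[-\tau,\tau]$ its pole height is
$$g^b(t)=G_0\big((t/\tau)^2+b/100+o(1)\big). \tag{6.1}$$

We first attach a neck to $S=S^b(-\tau)$. Let $\theta_S(r)$ be the tangent angle of $S$ near the south pole, and let $a_0=g^b(-\tau)/L_0$. Define a profile by
$$r\sin\theta=r\sin\theta_S(r)+a_0\chi(r/\ell_0),\qquad z=\int_a^r\tan\theta\,dr\qquad(a\le r\le\ell_0),$$
where $a=a_0+O(a_0^2)$ is the radius at which $\sin\theta=1$. Continue it by a vertical translate of $S$.

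Then $H=H_S+a_0\chi'(r/\ell_0)/(\ell_0r)$ is a smooth function of $r$. So the doubled surface is smooth, and $D\le C\delta^2$. For $r\le\ell_0$, direct integration gives
$$z_S-z=a_0\log(\ell_0/r)+O\Big(G_0\frac{\log\Lambda_0}{\Lambda_0}\Big),\qquad\beta\le\frac{a_0}r+\frac{Ca_0^2}{r^2}+CG_0 .$$
Elsewhere $\beta\le CG_0\log\Lambda_0/\Lambda_0$. Thus the surface is admissible, and $\Pi=o(1)$.

Now apply Lemma 4.3. This changes $E$ by $O(a^2)$ and $P$ by $O(a^3\ell_0^{-2})$. We obtain initial surfaces with $\Pi\le1$ which depend smoothly on $p=(b,\sigma)\in[-1,1]^2$.

Let $M_p(t)$ be the corresponding solution. Let $\mathcal I_p$ be the maximal initial subinterval of $[-\tau,\tau]$ on which it is smooth and admissible. We call $p$ *good* if $\mathcal I_p=[-\tau,\tau]$ and $M_p$ is slow. For good $p$, put
$$Y(p)=2y(\tau)/D(\tau)^{1/2}\in[-1,1].$$
This number depends only on the surface $M_p(\tau)$.

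**Lemma 6.1.** *If $M_p$ is slow on $\mathcal I_p$ and $\inf a>0$, then $p$ is good. A limit of good parameters with a common positive lower bound for $a$ is good. The good parameters with $|Y|<1$ form an open set.*

*Proof.* By Corollary 4.2, $D\le C\delta^2$, and the graph function of the outer part changes by at most $C\tau^{1/2}$ in $L^2$. By Lemma 3.2 this function is bounded in $C^{1,1/2}$. By interpolation, its $C^1$-norm stays below $C\delta+o(1)<\varepsilon/2$. So admissibility cannot be lost while the solution is smooth.

If $a$ is bounded below, Lemma 3.2 excludes concentration of $\int|A|^2$. By (B), the solution remains smooth. This proves the first claim, and the second follows with (A). If $|Y|<1$, then $D>4y^2$ on $[-\tau,\tau]$ by Corollary 4.2. This is an open condition. ∎

**Lemma 6.2.** *There is a convergent sequence of good parameters $p_n=(b_n,\sigma_n)\to p_*$ with $Y(p_n)=0$ and $\min_ta\to0$.*

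*Proof.* Let $U_\pm$ be the set of those $p$ for which there is $t\in\mathcal I_p$ with $\pm y(t)>0$, and with $D(t)<4y(t)^2$ or $t=\tau$. These sets are open. They are disjoint by Corollary 4.2, and they contain the sides $\sigma=\pm1$ by Lemma 4.3. By a standard fact of plane topology, cf. [16], their complement in the square contains a compact connected set $\mathcal C$ which meets both sides $b=\pm1$.

For $p\in\mathcal C$ the solution is slow on $\mathcal I_p$, and $Y(p)=0$ if $p$ is good. Proposition 5.2 gives $aL_0=g^b+o(G_0)$ on $\mathcal I_p$. If $b=1$, then $a$ is bounded below by (6.1), so $p$ is good. If $b=-1$, then $g^b(0)=-G_0/100$, so $0\notin\mathcal I_p$ and $p$ is not good.

The good points form a relatively open subset of $\mathcal C$. Since $\mathcal C$ is connected, they accumulate at a point $p_*$ which is not good. Lemma 6.1 gives $\min a\to0$. ∎

The following iteration shows that the neck can come close to vanishing only near one instant.

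**Lemma 6.3.** *Let $p=p_n$ with $n$ large, and let $a$ attain its minimum at the time $T$. Then $|T|\le\tau/8$. There are an integer $J$, with $J\to\infty$ as $n\to\infty$, and for $0\le j\le J$ numbers $G_j$, intervals $I_j$ with left endpoints $t_j$, and comparison flows $S_j$ on $[t_j,T_0]$ such that:*

1. *$|\log(G_j/\tau_j^2)|\le|\log c_0|+C\Lambda_j^{5/6}$. Moreover, $S_0=S^b$, and $S_{j+1}$ differs from $S_j$ by at most $C\ell_j^{1/2}$.*
2. *$\tau_j\le|I_j|\le2\tau_j$, and $|g_j|+\tau_j|g_j'|\le10G_j$ on $I_j$. At time $t_j$ we have $\Pi_j\le1$.*
3. *$[-\tau,\tau]$ is covered by sets $Z_j\subset I_j$ on which $g_j\ge\eta G_j/2$. On $Z_j$ we have $|t-T|\le2\tau_j$, and $|t-T|\ge\tau_j/4$ if $j<J$.*
4. *$g_J\ge G_j/40$ on $Z_j\cap\{t>T\}$ for $j<J$, and $g_J\ge c(\delta)t^2$ on $[\tau,T_0]$.*

*Proof.* The bound on $T$ follows from Proposition 5.2 and (6.1). Put $t_0=-\tau$ and $I_0=I_0'=[-\tau,\tau]$. For $j\ge1$ we shall choose $t_j\in[T-\frac98\tau_j,T-\frac78\tau_j]$ and put
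$$I_j=[t_j,T+\tfrac34\tau_j],\qquad I_j'=[T-\tfrac34\tau_j,T+\tfrac34\tau_j].$$
Then $I_{j+1}\subset I_j'\subset I_j$. We prove items 1 and 2 by induction, together with
$$|\tau_j^2g_j''(T)-2G_j|\le\Lambda_j^{-1/6}G_j,\qquad\tau_j^3|g_j'''|\le\eta G_j\ \text{ on }I_j'. \tag{6.2}$$
All of this holds for $j=0$. Assume that it holds for $j$. By Proposition 5.2, uniformly in $j$,
$$aL_j=g_j+o(G_j)\qquad\text{on }I_j. \tag{6.3}$$

If $a(T)L_j>\eta G_j$, we stop and put $J=j$ and $Z_J=I_J$. Since $a\ge a(T)$, (6.3) gives $g_J\ge\eta G_J/2$ on $Z_J$.

Otherwise, (6.3) gives $g_j(T)\le2\eta G_j$, and $g_j\ge-\eta G_j$ on $I_j$. Taylor expansion at the two times $T\pm\eta^{1/2}\tau_j$ and (6.2) then show that $\tau_j|g_j'(T)|\le C\eta^{1/2}G_j$. Consequently, on $I_j'$,
$$g_j(T+\tau_j\bar t)=G_j\big(\bar t^{\,2}+O(\eta^{1/2})\big)\qquad\text{in }C^1\text{ with respect to }\bar t. \tag{6.4}$$
We fix $\eta$ so small that the error in (6.4) is below $1/100$. Then $g_j\ge G_j/20$ on
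$$Z_j=\{t\in I_j':|t-T|\ge\tau_j/4\}.$$

Put $G_{j+1}=\frac12\tau_{j+1}^2g_j''(T)$, so that $G_{j+1}/G_j=\frac14+O(\Lambda_j^{-1/6})$. Summing logarithms gives the bound in item 1, and hence $\ell_{j+1}^9\le G_{j+1}\le\ell_{j+1}^7$. Proposition 5.3 provides $t_{j+1}$ and $S_{j+1}$ with $\Pi_{j+1}\le1$.

By (6.4), $|g_j|+\tau_{j+1}|g_j'|\le4G_{j+1}$ on $I_{j+1}$. By (6.2), $\tau_{j+1}^3|g_j'''|\le\frac35\eta G_{j+1}$ there. The interval $I_{j+1}'$ has distance at least $\tau_{j+1}/8$ from $t_{j+1}$. So (5.8) shows that $g_{j+1}$ satisfies item 2 and (6.2). This completes the induction.

The process stops because $a(T)>0$ and $G_j\to0$. Also $J\to\infty$, because $a(T)\to0$ as $n\to\infty$. Item 3 holds by construction.

For item 4, let $t\ge T+\tau_j/4$. We have $G_i\le2^{-15(i-j)/8}G_j$ for $i\ge j$. Summation of (5.8) therefore gives
$$|g_J(t)-g_j(t)|\le o(1)\sum_{i=j}^{J-1}G_i\Big(\frac{t-T}{\tau_i}\Big)^{13/8}\le o(1)\,G_j\Big(\frac{t-T}{\tau_j}\Big)^{13/8}.$$
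This proves the first claim. The second follows with $j=0$, since $g_0\ge c(\delta)G_0(t/\tau)^2$ on $[\tau,T_0]$ by Lemma 2.2. ∎

Next we show that a vanishing change of $\sigma$ has a definite effect at time $\tau$.

**Lemma 6.4.** *For large $n$ there is $\sigma_n'>\sigma_n$ with $\sigma_n'-\sigma_n\to0$ and the following properties. For $\sigma\in[\sigma_n,\sigma_n']$, the parameter $(b_n,\sigma)$ is good, and its solution satisfies $\Pi_j\le2$ at time $t_j$ for all $j\le J$. Here the data of Lemma 6.3 are those of $p_n$. Moreover, $|Y(b_n,\sigma_n')|=1$.*

*Proof.* Let $[\sigma_n,\sigma_n')$ be the maximal interval on which $(b_n,\sigma)$ is good, $|Y|<1$, and $\Pi_j<2$ for all $j\le J$. It is nonempty by Lemmas 6.1 and 6.3. On this interval, Proposition 5.2 applies on every $I_j$. Let $\varphi$ be the normal velocity in $\sigma$. By Lemma 4.3, item 3 of Corollary 4.2 applies to it.

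We first bound the total variation at time $\tau$. At this time $a=(1+o(1))a_1$, where $a_1=g^{b_n}(\tau)/L_0$ is independent of $\sigma$. Consider the weighted volume of the neck,
$$\Phi(\sigma)=\frac12\int r^2\psi(z/a_1)\,dz .$$
By (3.2), $z/a_1=x+o(1)$ in $C^1$ on bounded intervals of $x$. Hence
$$\Phi'=-\int w\,\partial_x\big(\psi(z/a_1)\big)\,dx=y_\varphi+o(1)N^{1/2}\ge\tfrac14N(\tau)^{1/2}.$$
Since $\Phi$ is bounded, $\int_{\sigma_n}^{\sigma_n'}N(\tau)^{1/2}d\sigma\le C$.

On $I_j$ we have $a\le G_j$, and $|I_j|\ge G_j$. So (4.4) implies
$$\int_{\sigma_n}^{\sigma_n'}N(t)^{1/2}d\sigma\le C\exp(-cG_j^{-3})\qquad\text{for }t\le t_j,\ j\le J. \tag{6.5}$$
Take $t=-\tau$ and $j=J$. By Lemma 4.3, $N(-\tau)$ has a positive lower bound independent of $n$. Therefore $\sigma_n'-\sigma_n\to0$.

Now take $t=t_j$. The surface $S_j(t_j)$ does not depend on $\sigma$. As in (5.6),
$$\partial_\sigma E=\int_Mf\varphi-ad_s(0)\partial_\sigma a,\qquad\Big|\int_Mf\varphi\Big|\le\|f_s\|N^{1/2}\le CN^{1/2},\qquad|\partial_\sigma P|\le C\ell_j^{-2}N^{1/2}.$$
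The factor $ad_s(0)$ is a function of $a$ alone, bounded by $a$. So its term changes $E$ in total by at most $\sup a^2\le CG_j^2/\Lambda_j^2$. Together with (6.5), this shows that $\Pi_j\le1+o(1)$ on the whole interval, uniformly in $j$ and $n$.

By Proposition 5.2 and item 3 of Lemma 6.3,
$$\eta G_j/4\le aL_j\le11G_j\qquad\text{on }Z_j,\ j\le J. \tag{6.6}$$
So $a$ is bounded below independently of $\sigma$. By Lemma 6.1, $(b_n,\sigma_n')$ is good. In particular $\sigma_n'<1$, and at this parameter all $\Pi_j<2$. If also $|Y|<1$, the interval would not be maximal. Hence $|Y|=1$. ∎

*Proof of Theorem 1.1.* Let $\omega\in[0,1]$. By Lemmas 6.2 and 6.4 and the intermediate value theorem, there are good parameters $p_n^\omega\to p_*$ with $|Y(p_n^\omega)|=\omega$ whose solutions satisfy (6.6). By Proposition 5.2 and Lemma 5.1, the doubled solutions are embedded on all of $[-\tau,\tau]$. Their initial surfaces converge in $C^\infty$ to the double $\Sigma_0$ of $M_{p_*}(-\tau)$.

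The data of Lemma 6.3 depend on $n$ but not on $\omega$. Pass to a subsequence along which the times $T$ converge, and denote the limit by $T$ again. By the Arzelà–Ascoli theorem we may assume that $t_j$, $G_j$, and $S_j$ converge for each $j$, and that the flows $S_J$ converge to a comparison flow $S_\infty$ on $[T,T_0]$.

By items 2 and 4 of Lemma 6.3, the pole height of $S_\infty$ vanishes at $T$ and is positive on $(T,T_0]$. By item 1, $S_\infty$ differs from $S^0$ by $o(1)$. So Lemma 2.2 shows that $S_\infty$ exists for all later times, stays in $\{z>0\}$, and converges to a round sphere. It is smooth for $t>T$ by parabolic regularity. Let $\Sigma_*$ be the union of $S_\infty(T)$ and its mirror image. This proves item 2 of the theorem.

By (6.6), the waist radii of $M_{p_n^\omega}$ are bounded below on compact subsets of $[-\tau,\tau]\setminus\{T\}$, uniformly in large $n$. By Lemma 3.2, (A), and (B), a further subsequence converges smoothly there to an admissible solution $M^\omega(t)$. For $t<T$ this solution equals $M_{p_*}(t)$, whatever the value of $\omega$. The hypotheses of Lemma 5.1 pass to the limit, so the double of $M^\omega(t)$ is embedded for $t\ne T$. On $M^\omega(\tau)$ we have $2|y|/D^{1/2}=\omega$. Hence these surfaces are pairwise distinct.

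Estimate (6.6) and item 1 of Lemma 6.3 give $a(t)=|t-T|^{2+o(1)}$ as $t\to T$. By (3.2), the rescaled neck converges to a catenoid.

On $I_j$ the distance from $M^\omega(t)$ to $S_j(t)$ is at most $CG_j$, and $S_j(t)$ differs from $S_\infty(T)$ by at most $C(\tau_j+\ell_j^{1/2})$ in $C^0$. Therefore $M^\omega(t)\to S_\infty(T)$ as $t\to T$ from either side. By the curvature bounds of Lemma 3.2, the convergence holds in $C^1$ away from the origin. The same lemma bounds $\int|A|^2$, and it bounds the area of the inner piece $r\le\rho$ by $C\rho^2$.

So the area and the integrals $\int_{\Omega_t}\zeta$ are continuous at $T$ for each continuation. Since (1.3) holds for $t\ne T$ and $D$ is bounded, it holds in integrated form across $T$. A shift of time, with $T_*=T+\tau$ and $T_1=2\tau$, completes the proof. ∎

The upper half of a connected symmetric solution above meets $\{z=0\}$ orthogonally and satisfies the no-flux condition. Theorem 1.1 therefore has the following consequences.

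**Corollary 6.5.**

1. *The classical time-$T_1$ map of (1.1) has no extension to $\Sigma_0$ which is continuous from the $C^\infty$-topology to the Hausdorff distance, or to the $L^1$-distance of the enclosed sets.*
2. *For (1.1)–(1.2) with $\alpha=\pi/2$, there is a smooth embedded drop in the upper half-space whose contact line shrinks to a point in finite time. Afterwards the drop can leave the plane, or it can remain attached in a continuum of different ways.*

**Remark 6.6.** The surface $\Sigma_0$ is found at a threshold, and we make no claim about generic data or about the conical pinch-off of [20]. The connected continuations are constructed only up to time $T_1$. Other contact angles and the planar problem of [1] are not treated here.
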